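\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathbb D}
\newcommand{\tD}{\widetilde{\mathbb D}}
\newcommand{\bD}{\mathbf D}
\newcommand{\tbD}{\widetilde{\mathbf D}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Hf}{H^1_{\mathrm f}}
\newcommand{\tH}{\widetilde H^1_{\mathrm f}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\hp}{\mathfrak h_p}
\newcommand{\hw}{\mathfrak h^{\textup{c-wt}}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}
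\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Exceptional zeros in arbitrary rank]{On exceptional zeros of non-ordinary $p$-adic $L$-functions in arbitrary rank and the non-degeneracy of $p$-adic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight which is semistable and non-crystalline at $p$ and whose $p$-adic $L$-function has an exceptional zero at the central point. Let $r$ be the rank of its Bloch--Kato Selmer group. For every $r$ we prove a $p$-adic Birch and Swinnerton-Dyer formula for the derivatives of order $r+1$, in the cyclotomic and weight variables. This extends formulae of Benois and B\"uy\"ukboduk, which read $0=0$ when $r\geq2$. For each $p\geq5$ we then show that the $p$-adic height is non-degenerate, and that the $p$-adic $L$-function has a zero of order exactly two, for a positive proportion of the newforms of a suitable bounded level in every large weight.
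\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime. This article concerns the conjecture of Mazur, Tate and Teitelbaum \cite{MTT} for a newform $f$ of even weight $k$ on $\Gamma_0(Np)$, where $p\nmid N$ and $a_p(f)=p^{k/2-1}$. We call such newforms \emph{exceptional}. They are non-ordinary when $k>2$. Let $r$ be the dimension of the Bloch--Kato Selmer group of $f$ at the central point. Stated in terms of $r$, the conjecture says that the $p$-adic $L$-function $L_p(f,s)$ vanishes at $s=k/2$ to order exactly $r+1$, with leading term a $p$-adic regulator times arithmetic factors.

The first derivative was computed by Greenberg and Stevens \cite{GS} in weight $2$, and by Kato--Kurihara--Tsuji and Stevens in general; see \cite{Be14}. The second derivative was studied in weight $2$ by B\"uy\"ukboduk, Venerucci and Disegni \cite{Bu,Ve16,Di}. In arbitrary weight, Benois and B\"uy\"ukboduk \cite[Theorems A and C]{BB} expressed it through a $2\times2$ regulator formed with the Beilinson--Kato class. Their work leaves two problems open. The Beilinson--Kato class is zero when $r\geq2$, so the formula says nothing in that case. And their conclusion that the order of vanishing is two \cite[Corollary E]{BB} assumes both the non-vanishing of an Abel--Jacobi image and the non-degeneracy of the $p$-adic height. We prove a formula for all $r$, and we prove that the order is two, with neither assumption, for a positive proportion of forms.

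We now fix notation. Let $W_f$ be Deligne's representation, with coefficients in a finite extension $E$ of $\QQ_p$ with ring of integers $\OO$. Put $V=V_f=W_f(k/2)$. Fix a stable lattice $T\subset V$ and an alternating pairing $V\times V\to E(1)$ which is perfect on $T$. Let $b_f$ be the basis of $\mathrm{Fil}^0\bD_{\rm st}(V)$ given by $f$. We write $L_p(f,s)$ for the branch of the $p$-adic $L$-function through the central point (it is $L_{p,\alpha}(f,\omega^{k/2},s)$ in \cite{BB}), with the period determined by $T$ and $b_f$.

The extended Selmer group sits in an exact sequence
\[
0\longrightarrow E\,x_0\longrightarrow\tH(V)\longrightarrow\Hf(\QQ,V)\longrightarrow0
\]
and carries a symmetric cyclotomic height pairing $\hp$. The class $x_0$ and a local constant $\nu\in E^\times$ are defined in \S\ref{sec:selmer}. They play the roles of the Tate period and of its valuation. Let $x_1,\dots,x_r\in\tH(V)$ lift a basis of $\Hf(\QQ,V)$.

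Even when the Beilinson--Kato class vanishes, its Iwasawa-theoretic version defines an element of the determinant of the Galois cohomology of $V$. By duality this element has the form $c_f\cdot(x_1\wedge\dots\wedge x_r)^{\otimes2}$ with $c_f\in E$; see Definition~\ref{def:c}. The definition of $c_f$ involves neither heights nor $p$-adic $L$-functions. We do not keep track of signs in determinants, and write $\pm$ for them.

\begin{thma}
For every exceptional newform $f$ we have $\ord_{s=k/2}L_p(f,s)\geq r+1$ and
\[
\frac{L_p^{(r+1)}(f,k/2)}{(r+1)!}=\pm\frac{\Gamma(k/2)}{1-p^{-1}}\cdot\frac{c_f}{\nu}\cdot\det\big(\hp(x_i,x_j)\big)_{0\leq i,j\leq r}.
\]
\end{thma}

Remark~\ref{rem:recover} explains how this contains \cite[Theorem A]{BB}, up to sign. The constant $c_f$ can be computed up to a unit. Let $\xi_f$ be the quotient of the two sides of Kato's main conjecture \cite[Conjecture 12.10]{Ka}, and let $\xi_f(\mathbf 1)$ be its value at the trivial character. Write $[Y]$ for the Fitting ideal of a finite $\OO$-module $Y$. The element $\xi_f$, the group $\Sha(T)$ and the Tamagawa ideals are defined in \S\ref{ss:sha}.

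\begin{corb}
Suppose that $x_1,\dots,x_r$ lift a basis of $\Hf(\QQ,T)$ modulo torsion. Then
\[
\frac{L_p^{(r+1)}(f,k/2)}{(r+1)!}\,\OO=\xi_f(\mathbf 1)\,\Gamma(k/2)\cdot\frac{[\Sha(T)]\prod_{v\mid Np}\Tam_v}{[H^0(\QQ,V/T)]^2}\cdot\frac{\det\hp}{\nu}.
\]
In particular $\ord_{s=k/2}L_p(f,s)=r+1$ if and only if $\xi_f(\mathbf 1)\neq0$ and $\hp$ is non-degenerate. If the Fontaine--Mazur invariant $\mathcal L(f)$ is non-zero, then $\nu^{-1}\det\hp=\pm\mathcal L(f)\det h^{\rm Nek}$, where $h^{\rm Nek}$ is Nekov\'a\v r's height on $\Hf(\QQ,V)$.
\end{corb}

Kato's conjecture says that $\xi_f$ is a unit. For forms that are non-crystalline at $p$ it is treated by Fouquet and Wan \cite{FW} under hypotheses on the residual representation. We do not use the conjecture anywhere.

Next let $\mathbf f$ be the Coleman family through $f$ and let $L_p(\mathbf f,\kappa,s)$ be its two-variable $p$-adic $L$-function. Let $\mathfrak I$ be the ideal of functions vanishing at $(k,k/2)$. The two-variable height pairing on $\tH(V)$ is
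\[
\mathbb H=\hp\cdot(s-\kappa/2)+\hw\cdot(\kappa-k),
\]
where $\hw$ is the skew-symmetric central critical pairing of \cite{BB}.

\begin{thmc}
For every exceptional newform $f$ we have $L_p(\mathbf f,\kappa,s)\in\mathfrak I^{r+1}$ and, with the same sign as in Theorem A,
\[
L_p(\mathbf f,\kappa,s)\equiv\pm\frac{\Gamma(k/2)}{1-p^{-1}}\cdot\frac{c_f}{\nu}\cdot\det\big(\mathbb H(x_i,x_j)\big)_{0\leq i,j\leq r}\pmod{\mathfrak I^{r+2}}.
\]
\end{thmc}

These three statements are proved in \S\ref{sec:bsd}. The method of descent for determinants is that of Kato, Perrin-Riou \cite{PR} and Nekov\'a\v r \cite{Ne06}. For elliptic curves and one variable, a formula of this kind in arbitrary rank is due to Burns, Kurihara and Sano \cite{BKS}. Two-variable regulators for Hida families go back to Venerucci \cite{Ve13}.

Our last result shows that both sides of Theorem A are often non-zero.

\begin{thmd}
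Let $p\geq5$. There are an integer $N$ prime to $p$ and a real number $\delta>0$ with the following property. For every sufficiently large even $k$, at least $\delta k$ exceptional newforms $f$ of weight $k$ and level dividing $Np$ have root number $-1$ and satisfy
\[
\dim_E\Hf(\QQ,V_f)=1,\qquad \ord_{s=k/2}L_p(f,s)=2 .
\]
For these forms $\hp$ is non-degenerate and $c_f\neq0$.
\end{thmd}

There are $O(k)$ newforms of weight $k$ and level dividing $Np$, so this is a positive proportion. The non-vanishing theorems for $p$-adic heights closest to this one use complex multiplication, as in \cite{BuDi}, or two Frobenius eigenvalues. In the second situation one shows that the heights attached to the two eigenvalues cannot both vanish; see \cite{AKS} for higher weights, where the localisation of the Selmer group at $p$ is assumed non-zero. An exceptional form has no complex multiplication and has only one refinement.

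We compare instead two quadratic twists of $f$ which have the same Galois representation at $p$. If both $p$-adic $L$-functions vanish to order at least three, then the determinant of the two local Beilinson--Kato classes has a double zero. This determinant does not involve the triangulation, so by work of Nakamura \cite{Na23} it interpolates over a universal deformation ring. We show that its derivative is non-zero at one form of weight two. A multiplicity estimate of Fu \cite{Fu} then shows that it is non-zero at $\gg k$ forms of weight $k$. Pairs of Beilinson--Kato classes of quadratic twists occur in the proofs of Perrin-Riou's conjecture in \cite{BDV,BSTW}. The zero of the Euler factor at a level-raising prime, which we use in weight two, is familiar from \cite{EPW}, and our auxiliary primes are modelled on those of \cite{BD}.

\begin{rem}
These results fall short of the full conjecture. We do not relate $c_f$ to the complex leading term when $r>0$, and Theorem D is about the Selmer rank and not the complex order of vanishing. One expects its conclusion for almost all exceptional forms of root number $-1$ in any given level. Our argument does not give this, because it does not tell which of the two twists has a double zero.
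\end{rem}

\section{Selmer complexes and $p$-adic heights}\label{sec:selmer}

Let $\chi$ be the cyclotomic character and $\langle\chi\rangle$ its pro-$p$ part. Let $\QQ_\infty$ be the cyclotomic $\ZZ_p$-extension, $\Gamma_0$ its Galois group and $\gamma$ a generator. Put $\Lambda=\OO[[\Gamma_0]]=\OO[[X]]$ with $X=\gamma-1$. Iwasawa cohomology is taken along $\QQ_\infty$ unless we say otherwise. Let $S$ be the set of primes dividing $Np$, and $G_S$ the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\infty\}$.

\subsection{Local cohomology}\label{ss:local}
For $\ell\mid N$ we have $H^0(\QQ_\ell,V)=0$ by local--global compatibility. Hence $\RG(\QQ_\ell,V)$ and the unramified local condition at $\ell$ are acyclic. At $p$, the space $D=\bD_{\rm cris}(V)$ is a line on which $\varphi=p^{-1}$. Hence $H^0(\QQ_p,V)=H^2(\QQ_p,V)=0$.

The line $D$ defines an exact sequence of $(\varphi,\Gamma)$-modules
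\[
0\longrightarrow\DD\longrightarrow\bD^\dagger_{\rm rig}(V)\longrightarrow\tD\longrightarrow0,
\]
where $\DD$ and $\tD$ have rank one, with characters $|x|x^{k/2}$ and $x^{1-k/2}$. They are Tate dual to each other. Write $\langle\,,\rangle$ for the pairing between $H^1(\tD)$ and $H^1(\DD)$. We use the following facts from \cite[\S4.1]{BB}.
\begin{enumerate}
\item[(a)] The space $H^0(\tD)=\bD_{\rm st}(V)/D$ is spanned by the image $d$ of $b_f$, and $H^2(\tD)=0$. The classes $\Psi_1=[(-d,0)]$ and $\Psi_2=\log\chi(\gamma)[(0,d)]$ in the Fontaine--Herr complex form a basis of $H^1(\tD)$, and $\Psi_1$ spans $\Hf(\tD)$.
\item[(b)] The coboundary $\partial^{\rm loc}d\in H^1(\DD)$ does not lie in $\Hf(\DD)$. Equivalently,
\[
\nu:=\langle\Psi_1,\partial^{\rm loc}d\rangle\neq0.
\]
\item[(c)] The kernel of $H^1(\QQ_p,V)\to H^1(\tD)$ is $\Hf(\QQ_p,V)$.
\end{enumerate}
For $y\in H^1(\QQ_p,V)$ write $\exp^*(y)=e(y)b_f$. Then $e$ identifies $H^1(\QQ_p,V)/\Hf(\QQ_p,V)$ with $E$. The dual exponential is functorial for $(\varphi,\Gamma)$-modules and is defined by inverting the cup product with $\log\chi$ \cite[\S2.4]{Na14}. It kills $\Psi_1$ and sends $\Psi_2$ to $\pm d$. Therefore
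\begin{equation}\label{eq:e}
\text{the image of $y$ in $H^1(\tD)$ lies in }\pm e(y)\Psi_2+E\Psi_1 .
\end{equation}

\subsection{The two-variable Selmer complex}
Put $t=\kappa-k$ and $\sigma=s-\kappa/2$. Let $B$ be the affinoid algebra of a closed polydisc about $t=\sigma=0$, which we shrink when necessary. Let $W_{\mathbf f}$ be the Galois representation of the Coleman family, and set
\[
\mathbf V=W_{\mathbf f}(k/2)\otimes\langle\chi\rangle^{t/2-\sigma}.
\]
The triangulation of $V$ extends to an exact sequence $0\to\bD\to\bD^\dagger_{\rm rig}(\mathbf V)\to\tbD\to0$ over $B$. The character of $\tbD$ takes the value $\mathbf a_p(\kappa)^{-1}$ at $p$, where $\mathbf a_p$ is the $U_p$-eigenvalue of $\mathbf f$ \cite[\S4.2]{BB}. We may assume that $\mathbf f$ has constant slope $k/2-1$. Define
\begin{equation}\label{eq:cone}
\mathbf S=\mathrm{cone}\big(\RG(G_S,\mathbf V)\longrightarrow\RG(\tbD)\big)[-1].
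\end{equation}

All these complexes are perfect and commute with base change \cite{Po,KPX}. After shrinking, the local complexes of $\mathbf V$ at the primes $\ell\mid N$ are acyclic and $H^2(\QQ_p,\mathbf V)=0$. So $\mathbf S$ is the Selmer complex of \cite{BB}, up to a change of coordinates. Its fibre at the origin has cohomology only in degrees $1$ and $2$. These groups are $\tH(V)$ and, by duality, $\tH(V)^*$. We let $x_0\in\tH(V)$ be the coboundary of $d$.

Lift the basis $x_0,\dots,x_r$ and its dual basis. After shrinking again, we obtain a presentation
\begin{equation}\label{eq:model}
\mathbf S\simeq\big[B^{r+1}\xrightarrow{\ \mathsf M\ }B^{r+1}\big]\quad\text{in degrees $1$ and $2$},\qquad\mathsf M\equiv0\bmod\mathfrak I .
\end{equation}
The class of $\mathsf M$ modulo $\mathfrak I^2$ is the Bockstein map, and the pairing that it defines is $\mathbb H=\hp\,\sigma+\hw\,t$ \cite[\S4.3]{BB}. Putting $\Theta=\det\mathsf M$, we get
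\begin{equation}\label{eq:theta}
\Theta\equiv\det\big(\mathbb H(x_i,x_j)\big)\pmod{\mathfrak I^{r+2}}.
\end{equation}

Let $R=E[[\sigma]]$ be the completed local ring of the line $t=0$ at the origin. It is also the completion of $\Lambda[1/p]$ at $X=0$. A subscript $R$ denotes base change to $R$.

\section{Perrin-Riou's logarithm and the zeta element}

\subsection{Beilinson--Kato classes}
Let $g$ be a newform of even weight $\kappa$ and trivial character, with level divisible only by primes in a finite set $S\ni p$. Put $V_g=W_g(\kappa/2)$. Kato attaches a class $z_g\in H^1_\Iw(G_S,V_g)$ to a basis of one eigenline of complex conjugation. When a lattice is given, we take a basis of the eigenline in that lattice.

\begin{thm}[Kato {\cite[Theorems 12.4, 12.5 and 16.6]{Ka}}]\label{thm:kato}\leavevmode
\begin{enumerate}
\item[(i)] The $\Lambda[1/p]$-module $H^1_\Iw(G_S,V_g)$ is free of rank one, and $H^2_\Iw(G_S,V_g)$ is torsion.
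\item[(ii)] Let $\mathfrak q$ be a maximal ideal of $\Lambda[1/p]$ such that $H^2_\Iw(\QQ_v,V_g)_{\mathfrak q}=0$ for all $v\in S$. Then
\[
\len H^2_\Iw(G_S,V_g)_{\mathfrak q}\leq\len\big(H^1_\Iw(G_S,V_g)/z_g\big)_{\mathfrak q}.
\]
\item[(iii)] Let $|j|<\kappa/2$ and let $\psi$ be a character of $\Gamma_0$ of finite order. The dual exponential of the specialisation of $z_g$ at $\langle\chi\rangle^j\psi$ is the corresponding critical $L$-value of $g$, without its Euler factor at $p$, divided by a period independent of $\psi$.
\item[(iv)] For a refinement of $g$ of slope less than $\kappa-1$, Perrin-Riou's logarithm sends $\res_pz_g$ to the $p$-adic $L$-function. The twist $V_g\otimes\langle\chi\rangle^{-\sigma}$ corresponds to $s=\kappa/2+\sigma$.
\end{enumerate}
\end{thm}

For a suitable $j$, infinitely many of the values in (iii) are non-zero. This follows from absolute convergence if $\kappa>2$ and from \cite{Ro} if $\kappa=2$. In particular $\res_pz_g\neq0$, and $L_p(f,s)$ is a non-zero element of $R$.

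The logarithm in (iv) is given by pairing with an Iwasawa class of the annihilator of the submodule in the triangulation \cite[\S5.1]{BB}. It therefore factors through the Iwasawa cohomology of the rank-one quotient.

\subsection{The logarithm at an exceptional zero}
For $f$, we form the logarithm with the vector of $D$ whose pairing with $b_f$ is $1$. This gives an $R$-linear map
\[
\Log:H^1(\tbD_R)\longrightarrow R,\qquad\Log(z_f)=L_p(f,k/2+\sigma).
\]
Put $C=(1-p^{-1})^{-1}\Gamma(k/2)$. By Benois' computation of the derivative of the large exponential (\cite[Proposition 1.3.7]{Be14}; see \cite[\S5.2]{BB}), if $y$ reduces to $a_1\Psi_1+a_2\Psi_2$ modulo $\sigma$, then
\begin{equation}\label{eq:log}
\Log(y)\equiv\pm C\,a_1\,\sigma\pmod{\sigma^2}.
\end{equation}

\begin{lemma}\label{lem:local}
There is a presentation
\[
\RG(\tbD_R)\simeq\big[Ru_0\longrightarrow Ru_1\oplus Ru_2\big],\qquad u_0\mapsto\sigma u_2,
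\]
in degrees $0$ and $1$, where $u_0,u_1,u_2$ reduce to $d,\Psi_1,-\Psi_2$. Thus $H^1(\tbD_R)=Ru_1\oplus Eu_2$. Moreover $\Log(u_1)\equiv\pm C\sigma\bmod\sigma^2$, and $H^2(\bD_R)$ has length one.
\end{lemma}

\begin{proof}
By \S\ref{ss:local}(a), a minimal presentation has terms of ranks $1$ and $2$, and its differential is divisible by $\sigma$. Let $u_0$ lift $d$ and write its image as $\sigma u_2$. The reduction of $u_2$ is the Bockstein of $d$. In $\tD\otimes\langle\chi\rangle^{-\sigma}$ we have $(\varphi-1)d=0$ and $(\gamma-1)d\equiv-\sigma\log\chi(\gamma)\,d\bmod\sigma^2$. So this Bockstein is $-\Psi_2$, and any lift $u_1$ of $\Psi_1$ completes the basis. The value of $\Log(u_1)$ is given by \eqref{eq:log}. By Tate duality, $\RG(\bD_R)$ is the dual of the displayed complex, shifted by $2$ and with $\sigma$ replaced by $-\sigma$. Hence $H^2(\bD_R)\cong R/\sigma$.
\end{proof}

\subsection{The zeta element}
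For a perfect complex $K$ put $\Delta(K)=\bigotimes_i(\det K^i)^{(-1)^{i+1}}$. Set
\[
\Delta_R=\Delta\big(\RG(G_S,\mathbf V_R)\big),\qquad\Delta_E=\Delta\big(\RG(G_S,V)\big)=\Delta_R/\sigma\Delta_R .
\]
By Theorem~\ref{thm:kato}(i), the line $\Delta_R$ is the submodule $\sigma^mH^1(G_S,\mathbf V_R)$ of $H^1(G_S,\mathbf V_R)[1/\sigma]$, where $m=\len H^2(G_S,\mathbf V_R)$. Theorem~\ref{thm:kato}(ii) says exactly that $z_f\in\Delta_R$. Let $\mathfrak z_f\in\Delta_E$ be its reduction.

Abbreviate $H^i=H^i(G_S,V)$ and $\Hf=\Hf(\QQ,V)$. The Poitou--Tate sequence
\begin{equation}\label{eq:PT}
0\to\Hf\to H^1\xrightarrow{\ e\ }E\to(\Hf)^*\to H^2\to0
\end{equation}
identifies $\Delta_E$ with $(\det\Hf)^{\otimes2}$.

\begin{define}\label{def:c}
The element $c_f\in E$ is defined by $\mathfrak z_f=c_f\cdot(x_1\wedge\dots\wedge x_r)^{\otimes2}$.
\end{define}

\begin{rem}\label{rem:recover}
Let $z\in H^1$ be the bottom class of $z_f$. If $z\neq0$, then $m=0$, so $H^2=0$ and $\mathfrak z_f=z$ spans $H^1$. By \eqref{eq:PT} this forces $r\leq1$. If in addition $L(f,k/2)=0$, then $r=1$ and we may take for $x_1$ a lift of $z$. The map $E\to(\Hf)^*$ sends $1$ to the Bloch--Kato logarithm $\log_{b_f}$, up to sign. Hence $c_f=\pm\log_{b_f}(\res_pz)^{-1}$. With this value, Theorems A and C become, up to sign, the formulae of \cite[Theorems A and C]{BB} for the Beilinson--Kato class. When $z=0$, both sides of those formulae vanish.
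\end{rem}

\section{A $p$-adic Birch and Swinnerton-Dyer formula in arbitrary rank}\label{sec:bsd}

\subsection{The cyclotomic variable}

\begin{prop}\label{prop:cyc}
We have $L_p(f,k/2+\sigma)=u(\sigma)\,\Theta(0,\sigma)$ with $u\in R$ and $u(0)=\pm C\,c_f/\nu$.
\end{prop}

\begin{proof}
The triangle \eqref{eq:cone} gives $\Delta_R=\Delta(\mathbf S_R)\otimes\Delta(\RG(\tbD_R))$. Let $\beta$ be the basis of this line formed from the bases in \eqref{eq:model} and Lemma~\ref{lem:local}. Write $z_f=v\beta$ with $v\in R$.

Since $\Log(z_f)\neq0$, the map $H^1(G_S,\mathbf V_R)\to H^1(\tbD_R)$ becomes an isomorphism after inverting $\sigma$. So $\mathbf S_R[1/\sigma]$ is acyclic, and the resulting trivialisation sends the basis of $\Delta(\mathbf S_R)$ to $\pm\Theta(0,\sigma)$. The basis $u_0^{-1}\otimes(u_1\wedge u_2)$ of $\Delta(\RG(\tbD_R))$ becomes $\pm\sigma^{-1}u_1$. Hence the image of $z_f$ in $H^1(\tbD_R)[1/\sigma]$ is $\pm v\,\Theta(0,\sigma)\,\sigma^{-1}u_1$. Applying $\Log$, we obtain the factorisation with
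\[
u=\pm v\,\sigma^{-1}\Log(u_1),\qquad u(0)=\pm C\,v(0).
\]

It remains to compute the reduction $\bar\beta\in\Delta_E$. The cohomology sequence of \eqref{eq:cone} at the origin is
\begin{equation}\label{eq:long}
0\to Ed\to\tH(V)\to H^1\to H^1(\tD)\to\tH(V)^*\to H^2\to0,
\end{equation}
and $\bar\beta$ is formed from the bases $d$, $(x_i)$, $(\Psi_1,\Psi_2)$ and $(x_i^*)$. By the construction of the duality, the map into $\tH(V)^*$ sends $y$ to the form $x\mapsto\pm\langle y,x_p^+\rangle$, where $x_p^+\in H^1(\DD)$ is the local component of $x$. The map onto $H^2$ is dual, up to sign, to the natural map from compactly supported cohomology to $\tH(V)$.

Divide \eqref{eq:long} by the acyclic subcomplex $Ed\to Ex_0$, in which $d\mapsto x_0$. By the description just given, the result contains \eqref{eq:PT} as a subcomplex, through the inclusions
\[
H^1(\QQ_p,V)/\Hf(\QQ_p,V)\subset H^1(\tD),\qquad(\Hf)^*\subset\tH(V)^*.
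\]
If $e(y)=1$, then $\Psi_1\wedge\Psi_2=\pm\Psi_1\wedge y$ by \eqref{eq:e}. The quotient by \eqref{eq:PT} is the complex $E\Psi_1\to Ex_0^*$. Its differential sends $\Psi_1$ to $\pm\nu x_0^*$, because the local component of $x_0$ is $\partial^{\rm loc}d$. Therefore $\bar\beta=\pm\nu\,(x_1\wedge\dots\wedge x_r)^{\otimes2}$, and $v(0)=\pm c_f/\nu$.
\end{proof}

Theorem A follows from Proposition~\ref{prop:cyc} and \eqref{eq:theta}.

\subsection{The weight variable}
Call a point $\kappa$ of the weight disc \emph{classical} if it is an integer with $\kappa>k$ and $\kappa\equiv k\bmod2(p-1)$. Classical points accumulate at $k$. At such a point, $\mathbf f_\kappa$ is a $p$-stabilisation of slope $k/2-1$ of a newform $g$ of level $N$, and $\mathbf V$ specialises to $V_g\otimes\langle\chi\rangle^{-\sigma}$.

The function $L_p(\mathbf f,\kappa,s)\in B$ specialises at a classical point to a scalar multiple of $L_p(\mathbf f_\kappa,s)$. We normalise it so that it specialises to $L_p(f,s)$ at $\kappa=k$; see \cite{Bel} and \cite[\S7.1]{BB}.

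\begin{prop}\label{prop:div}
After shrinking the polydisc, $\Theta$ divides $L_p(\mathbf f,\kappa,s)$ in $B$.
\end{prop}

\begin{proof}
Fix a classical $\kappa$ and a closed point of the $\sigma$-disc above it. Let $R'$ be the completed local ring of the disc at that point. We first show that
\begin{equation}\label{eq:fibre}
\ord_{R'}\Theta\leq\ord_{R'}L_p(\mathbf f_\kappa,s).
\end{equation}
The number $\mathbf a_p(\kappa)$ has complex absolute value $p^{(\kappa-1)/2}$, so it is not an integral power of $p$. Hence the fibre of $\tbD$ at our point has neither $H^0$ nor $H^2$. Thus $\RG(\tbD_{R'})$ is a free module $P$ of rank one, placed in degree $1$. The class $z_g$ has non-zero image in $P$, so the free rank-one module $H^1(G_S,\mathbf V_{R'})$ injects into $P$. We obtain an exact sequence
\[
0\to H^1(G_S,\mathbf V_{R'})/z_g\to P/z_g\to H^2(\mathbf S_{R'})\to H^2(G_S,\mathbf V_{R'})\to0 .
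\]
The local groups $H^2$ vanish on the whole polydisc, so Theorem~\ref{thm:kato}(ii) applies. It gives
\[
\ord_{R'}\Theta=\len H^2(\mathbf S_{R'})\leq\len P/z_g .
\]
By Theorem~\ref{thm:kato}(iv), some linear form on $P$ sends $z_g$ to $L_p(\mathbf f_\kappa,s)$. This proves \eqref{eq:fibre}.

By Proposition~\ref{prop:cyc} we have $\Theta(0,\sigma)\neq0$. Apply Weierstrass preparation and division to germs at the origin. Then $\Theta$ is a unit times a distinguished polynomial $F$ in $\sigma$, and
\[
L_p(\mathbf f,\kappa,s)=F_1F+F_2,\qquad\deg_\sigma F_2<\deg_\sigma F .
\]
Shrink the polydisc so that these identities hold in $B$. Then shrink the $t$-disc so that all roots of $F(t,\cdot)$ lie in the $\sigma$-disc. For classical $\kappa$, \eqref{eq:fibre} shows that $F_2(\kappa-k,\cdot)$ vanishes at these roots with at least their multiplicities. So it is zero. The coefficients of $F_2$ thus have infinitely many zeros in an affinoid disc, and $F_2=0$.
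\end{proof}

\begin{proof}[Proof of Theorem C]
Write $L_p(\mathbf f,\kappa,s)=\mathbf u\,\Theta$ with $\mathbf u\in B$. Restricting to $t=0$ and using Proposition~\ref{prop:cyc}, we find $\mathbf u(0,0)=\pm Cc_f/\nu$. Now apply \eqref{eq:theta}.
\end{proof}

Restricting to the lines $t=0$ and $\sigma=0$ and eliminating $\mathbf u(0,0)$, we obtain an identity in which neither the zeta element nor the sign appears.

\begin{cor}
If $r$ is odd, then
\[
\mathrm{Pf}(\hw)^2\cdot L_p^{(r+1)}(f,k/2)=\det\hp\cdot\frac{d^{r+1}}{d\kappa^{r+1}}L_p(\mathbf f,\kappa,\kappa/2)\Big|_{\kappa=k}.
\]
\end{cor}

\subsection{Tate--Shafarevich groups}\label{ss:sha}
Let $\Sel\subset H^1(G_S,V/T)$ be the Bloch--Kato Selmer group, and let $\Sha(T)$ be its quotient by the maximal divisible subgroup. For $\ell\mid N$ let $I_\ell$ be the inertia group. Put
\[
\Tam_\ell=\big[H^1(I_\ell,T)_{\rm tors}^{\mathrm{Fr}_\ell=1}\big],\qquad
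\Tam_p=(1-p^{-1})^{-1}\,e\big(H^1(\QQ_p,T)\big)\,\big[H^0(\QQ_p,V/T)\big].
\]
For the Tate module of an elliptic curve, with a N\'eron differential in place of $b_f$, these ideals are generated by the usual Tamagawa numbers.

Let $\mathbf H^2(T)$ be the kernel of the map
\begin{equation}\label{eq:H2}
H^2_\Iw(G_S,T)\longrightarrow\bigoplus_{\ell\mid N}H^2_\Iw(\QQ_\ell,T),
\end{equation}
which is surjective by Poitou--Tate duality. Define $\xi_f\in\mathrm{Frac}\,\Lambda$, up to $\Lambda^\times$, by the equality of fractional ideals
\[
\mathrm{char}\big(H^1_\Iw(G_S,T)/\Lambda z_f\big)=\xi_f\cdot\mathrm{char}\,\mathbf H^2(T).
\]
If $z_f$ is not integral, the left side is defined by clearing denominators. By Theorem~\ref{thm:kato}(ii), $\xi_f$ has no pole at the trivial character.

\begin{prop}\label{prop:sha}
If $x_1,\dots,x_r$ lift a basis of $\Hf(\QQ,T)$ modulo torsion, then
\[
\frac{c_f}{1-p^{-1}}\,\OO=\xi_f(\mathbf 1)\cdot\frac{[\Sha(T)]\prod_{v\mid Np}\Tam_v}{[H^0(\QQ,V/T)]^2}.
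\]
\end{prop}

\begin{proof}
Let $\mathcal E_\ell$ be a characteristic element of $H^2_\Iw(\QQ_\ell,T)$. By local duality, this module consists of the Frobenius coinvariants of $T(-1)_{I_\ell}\otimes\Lambda$. The torsion of $T(-1)_{I_\ell}$ contributes a finite module, since $\ell$ is finitely decomposed in $\QQ_\infty$. Hence
\[
\mathcal E_\ell(\mathbf 1)\,\OO=\det(1-\mathrm{Fr}_\ell\mid V^{I_\ell})\,\OO\neq0 .
\]
Taking Frobenius invariants in $0\to V^{I_\ell}/T^{I_\ell}\to(V/T)^{I_\ell}\to H^1(I_\ell,T)_{\rm tors}\to0$ gives
\begin{equation}\label{eq:tam}
[H^0(\QQ_\ell,V/T)]=\mathcal E_\ell(\mathbf 1)\Tam_\ell .
\end{equation}
By \eqref{eq:H2}, the class $z_f$ is $\xi_f\prod_\ell\mathcal E_\ell^{-1}$ times a basis of $\Delta(\RG_\Iw(G_S,T))$. So $\mathfrak z_f$ is $\xi_f(\mathbf 1)\prod_\ell\mathcal E_\ell(\mathbf 1)^{-1}$ times a basis of the lattice $\Delta(\RG(G_S,T))\subset\Delta_E$.

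This lattice is computed by the integral form of \eqref{eq:PT}, in which $\vee$ is the Pontryagin dual:
\begin{multline*}
0\to\Hf(\QQ,T)\to H^1(G_S,T)\to e\big(H^1(\QQ_p,T)\big)\to\Sel^\vee\to H^2(G_S,T)\\
\to\bigoplus_{v\mid Np}H^0(\QQ_v,V/T)^\vee\to H^0(\QQ,V/T)^\vee\to0 .
\end{multline*}
The torsion of $\Hf(\QQ,T)$ is $H^0(\QQ,V/T)$. The torsion of $\Sel^\vee$ is $\Sha(T)^\vee$, and its free quotient is $\Hom(\Hf(\QQ,T),\OO)$. The determinant of a finite module $Y$ is $[Y]^{-1}\subset E$. Hence the lattice is
\[
e\big(H^1(\QQ_p,T)\big)\cdot\frac{[\Sha(T)]\prod_{v\mid Np}[H^0(\QQ_v,V/T)]}{[H^0(\QQ,V/T)]^2}\cdot(x_1\wedge\dots\wedge x_r)^{\otimes2}.
\]
Now use \eqref{eq:tam} and the definition of $\Tam_p$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The formula and the criterion follow from Theorem A and Proposition~\ref{prop:sha}. By \cite[\S4.3]{BB} we have $\hp(x_0,x_0)=\pm\nu\mathcal L(f)$. If this is non-zero, then the orthogonal complement of $x_0$ maps isomorphically onto $\Hf(\QQ,V)$, and $\hp$ restricts on it to $h^{\rm Nek}$ (\cite{Be21}; see \cite[\S7.2]{BB}). This gives the last assertion.
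\end{proof}

\section{Beilinson--Kato classes of two quadratic twists}

\subsection{A criterion for a double zero}
The module $H=H^1(\QQ_p,\mathbf V_R)$ is free of rank two over $R$, and it depends only on the restriction of $V$ to $G_{\QQ_p}$.

\begin{prop}\label{prop:pair}
Let $f_0,f_1$ be exceptional newforms of weight $k$ with $L(f_0,k/2)=L(f_1,k/2)=0$, and suppose that $V_{f_0}$ and $V_{f_1}$ are identified as representations of $G_{\QQ_p}$. If
\[
\res_pz_{f_0}\wedge\res_pz_{f_1}\notin\sigma^2\textstyle\bigwedge^2H,
\]
then $\ord_{s=k/2}L_p(f_i,s)=2$ for at least one $i$.
\end{prop}

\begin{proof}
The two forms have the same triangulation, and their logarithms agree up to a non-zero scalar. Consider the map $H\to H^1(\tbD_R)=Ru_1\oplus Eu_2$, and let $H'$ be the preimage of $\sigma^2Ru_1$. The quotient $H^1(\tbD_R)/\sigma^2Ru_1$ has length three. The cokernel of our map embeds in $H^2(\bD_R)$, which has length one by Lemma~\ref{lem:local}. Hence $H/H'$ has length at least two, and $\bigwedge^2H'\subset\sigma^2\bigwedge^2H$.

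By Theorem~\ref{thm:kato}(iii), the class $\res_pz_{f_i}$ reduces modulo $\sigma$ to an element of $\Hf(\QQ_p,V)$. By \S\ref{ss:local}(c), its image in $H^1(\tbD_R)$ is therefore $a_iu_1$ with $a_i\in\sigma R$. Lemma~\ref{lem:local} gives $\ord_{s=k/2}L_p(f_i,s)=1+\ord_\sigma a_i\geq2$. If both orders were at least three, then both classes would lie in $H'$, contrary to the hypothesis.
\end{proof}

No assumption on the $\mathcal L$-invariant is needed here.

\subsection{Auxiliary choices}\label{ss:choices}
From now on $p\geq5$.

\begin{lemma}
There is an elliptic curve $A/\QQ$ with squarefree discriminant and good supersingular reduction at $p$.
\end{lemma}

\begin{proof}
Choose integers $a,b_0$ with $a>0$ and $3\nmid a$ such that $y^2+y=x^3+ax+b_0$ is a supersingular elliptic curve modulo $p$. Replace $b_0$ by $b=b_0+pm$. The discriminant $-64a^3-27(4b+1)^2$ is an irreducible quadratic polynomial in $m$. Its values are prime to $6p$, and it has at most two roots modulo any other prime. So it takes a squarefree value \cite{Nag}.
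\end{proof}

Fix such a curve $A$, of conductor $N_A$. It is semistable, and inertia at each $q\mid N_A$ acts on $A[p]$ through a group of order $p$. The restriction of $A[p]$ to $G_{\QQ_p}$ is absolutely irreducible. It follows that $G_\QQ$ maps onto $\mathrm{GL}_2(\mathbb F_p)$ and hence, as $p\geq5$, onto $\mathrm{GL}_2(\ZZ_p)$; see \cite{Se}.

Consider quadratic characters $\eta$ with $\eta(q)=1$ for all $q\mid N_Ap$. The root number of the twist $A^\eta$ is $\varepsilon(A)\eta(-1)$, so both signs occur. By \cite[Theorem B]{FH} we can fix non-trivial characters $\eta_0,\eta_1$ of this kind with
\[
\ord_{s=1}L(A^{\eta_i},s)=i\qquad(i=0,1).
\]
Let $\Sigma_0$ be the set of primes dividing $N_Ap$ or one of the conductors of $\eta_0,\eta_1$. For a finite set $\Sigma$ of primes, write $z_g^\Sigma$ for the product of $z_g$ with the Euler factors of $g$ at the primes of $\Sigma\setminus\{p\}$, viewed in $\Lambda$.

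Both characters are trivial on $G_{\QQ_p}$. So the Beilinson--Kato classes of $A^{\eta_0}$ and $A^{\eta_1}$, which are integral because $A[p]$ is irreducible, localise to the same module $H^1_\Iw(\QQ_p,T_pA)\cong\ZZ_p[[X]]^2$. Let $w\in\ZZ_p[[X]]$ be the determinant of $\res_pz^{\Sigma_0}_{A^{\eta_0}}$ and $\res_pz^{\Sigma_0}_{A^{\eta_1}}$.

\begin{lemma}\label{lem:w}
We have $w(0)\neq0$.
\end{lemma}

\begin{proof}
The Euler factors do not vanish at $X=0$. The bottom class of $A^{\eta_0}$ has non-zero dual exponential by Theorem~\ref{thm:kato}(iii). The bottom class of $A^{\eta_1}$ localises into $\Hf(\QQ_p,V_pA)$. By \cite[Theorem A]{BDV}, this localisation is non-zero for any elliptic curve of analytic rank one with semistable reduction at the odd prime $p$. So the two localisations are linearly independent.
\end{proof}

Fix $n\geq2$ with $w(0)\not\equiv0\bmod p^n$, and fix a sign $\epsilon$. The maximal abelian subextension of $\QQ(A[p^n])$ is $\QQ(\mu_{p^n})$, while $\eta_0$ and $\eta_1$ are independent and unramified at $p$. By Chebotarev's theorem there is a prime $\ell\notin\Sigma_0$ such that
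\begin{equation}\label{eq:ell}
\ell\text{ generates }(\ZZ/p^n)^\times,\qquad a_\ell(A)\equiv\ell+1\bmod p^n,\qquad\eta_0(\ell)=-\eta_1(\ell)=\epsilon .
\end{equation}
In particular $\ell\not\equiv\pm1\bmod p$. Put $\Sigma=\Sigma_0\cup\{\ell\}$.

\subsection{Interpolation over the deformation ring}
Let $\mathscr R$ be the universal ring for deformations of $A[p]$ which are unramified outside $\Sigma$ and have determinant $\chi$. Let $\mathscr T$ be the universal deformation. Let $g$ be a newform of any even weight and trivial character, unramified outside $\Sigma$, such that $V_g$ reduces to $A[p]$. Then $V_g$ defines a homomorphism $\mathscr R\to\overline\QQ_p$, which we write as $a\mapsto a(g)$.

Since $A[p]$ is irreducible at $p$, the module $H^1_\Iw(\QQ_p,\mathscr T)$ is free of rank two over $\mathscr R[[X]]$ and commutes with base change.

\begin{prop}\label{prop:univ}
For $i=0,1$ there is a class $Z_i\in H^1_\Iw(\QQ_p,\mathscr T)$ whose specialisation at each $g$ as above is a scalar multiple of $\res_pz^\Sigma_{g\otimes\eta_i}$. At the point given by $T_pA$, the scalar is a unit.
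\end{prop}

\begin{proof}
We use the following case of \cite[Theorem 1.1]{Na23}. Let $p\geq5$, and let $\bar\rho$ be an odd two-dimensional representation, unramified outside $\Sigma$, which is absolutely irreducible on $G_{\QQ(\mu_p)}$ and on $G_{\QQ_p}$. Let $\rho$ be its universal deformation unramified outside $\Sigma$, with no condition on the determinant. Then there is a linear map from $\rho^*$ to the Iwasawa cohomology of $\rho^*(1)$ along $\QQ(\mu_{p^\infty})$. At the point $W_h$, for any newform $h$ of any character, it specialises to Kato's map multiplied by the Euler factors at $\Sigma\setminus\{p\}$.

Take $\bar\rho^*=A[p]\otimes\eta_i$. Evaluate the map on the sum of bases of the two eigenlines of complex conjugation. Twist by $\ZZ_p(-1)$, corestrict to $\QQ_\infty$ and localise at $p$. This gives $Z\in H^1_\Iw(\QQ_p,\rho^*)$. Let $Z_i$ be its specialisation along $\rho^*\to\mathscr T\otimes\eta_i$. In weight two we have $V_g=W_g^*$, so the assertions follow directly.

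Now let $g$ have weight $\kappa$, and put $h=g\otimes\eta_i$. Then $V_h=W_h^*(1-\kappa/2)$. Consider the family of deformations
\[
V_h\otimes\langle\chi\rangle^{\kappa/2-1}\psi,
\]
where $\psi$ runs over the characters of $\Gamma_0$. It is defined over a second copy $\Lambda'$ of the Iwasawa algebra. Let $T_h\subset V_h$ be a stable lattice. Iwasawa cohomology commutes with twisting by characters of $\Gamma_0$, so $Z$ gives an element
\[
Z'\in H^1_\Iw(\QQ_p,T_h)\,\widehat\otimes_\OO\,\Lambda' .
\]

If $\psi$ has finite order, the corresponding member of the family is $W_{h'}^*$, where $h'$ is a twist of $h$ by a Dirichlet character of $p$-power conductor. Then $Z'(\psi)$ is the localisation of the imprimitive Kato class of $h'$, untwisted. The $\Sigma$-imprimitive $L$-functions of the cyclotomic twists of $h'$ are those of the cyclotomic twists of $h$. By Kato's interpolation formula \cite[Theorem 12.5(1)]{Ka}, this global class therefore has the same dual exponentials as $z_h^\Sigma$, up to a constant factor. Infinitely many of them are non-zero, so Theorem~\ref{thm:kato}(i) shows that it is a scalar multiple of $z_h^\Sigma$.

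Identify $H^1_\Iw(\QQ_p,T_h)\cong\OO[[X]]^2$ with a product of copies of $\OO$. The $2\times2$ minors formed from the coordinates of $Z'$ and of $\res_pz_h^\Sigma$ lie in $\Lambda'$ and vanish at every $\psi$ of finite order. So they are zero. Since $\res_pz_h^\Sigma\neq0$, the class $Z'(\psi)$ is a scalar multiple of it for every $\psi$. Now take $\psi=\langle\chi\rangle^{1-\kappa/2}$.
\end{proof}

Choose a basis of $H^1_\Iw(\QQ_p,\mathscr T)$ and write
\[
\det(Z_0,Z_1)=\Phi_0+\Phi_1X+\cdots\in\mathscr R[[X]].
\]

\subsection{Level raising}

\begin{prop}\label{prop:one}
There is a newform $g$ of weight two on $\Gamma_0(N_A\ell)$ such that $V_g$ reduces to $A[p]$ and $\Phi_1(g)\neq0$.
\end{prop}

\begin{proof}
We first evaluate $\Phi_1$ at $A$. Let $\gamma_\ell\in\Gamma_0$ be the Frobenius at $\ell$. By Proposition~\ref{prop:univ} and \eqref{eq:ell}, the specialisation of $\det(Z_0,Z_1)$ at $A$ is a unit times $P_+P_-w$, where
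\[
P_\pm=1\mp a_\ell(A)\ell^{-1}\gamma_\ell^{-1}+\ell^{-1}\gamma_\ell^{-2}\equiv(1\mp\gamma_\ell^{-1})(1\mp\ell^{-1}\gamma_\ell^{-1})\pmod{p^n}.
\]
Since $\gamma_\ell$ generates $\Gamma_0$, the factor $1-\gamma_\ell^{-1}$ is $X$ times a unit. The other three factors are units because $\ell\not\equiv\pm1\bmod p$. So $\Phi_1(A)$ is a unit multiple of $w(0)$ modulo $p^n$, and
\begin{equation}\label{eq:PhiA}
\Phi_1(A)\not\equiv0\pmod{p^n}.
\end{equation}

We now follow Ribet's level-raising argument \cite{Ri}. Let $\mathfrak m$ be the maximal ideal attached to $A[p]$ in the algebra of Hecke operators outside $\Sigma$. Put
\[
L=H_1(X_0(N_A),\ZZ_p)_{\mathfrak m},\qquad L'=H_1(X_0(N_A\ell),\ZZ_p)_{\mathfrak m}.
\]
The ring $\mathscr R$ acts on both modules through the Hecke algebra. By Ihara's lemma \cite[\S4]{Ri}, the degeneracy map $\pi:L'\to L^2$ is surjective. Its transpose $\iota:L^2\to L'$ therefore has torsion-free cokernel, which is a lattice in the $\ell$-new part. We also have
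\[
\pi\iota=\begin{pmatrix}\ell+1&T_\ell\\T_\ell&\ell+1\end{pmatrix}.
\]

Suppose that $\Phi_1$ vanishes at all $\ell$-new eigenforms occurring in $L'$. Then $\Phi_1L'\subset\iota L^2$, and so $\Phi_1L^2\subset\pi\iota L^2$. Let $\lambda:L\to\ZZ_p$ be a surjection on which all Hecke operators act by their eigenvalues on $A$. The surjection $(y_1,y_2)\mapsto\lambda(y_1-y_2)$ sends $\pi\iota L^2$ onto $(\ell+1-a_\ell(A))\ZZ_p\subset p^n\ZZ_p$. It sends $\Phi_1L^2$ onto $\Phi_1(A)\ZZ_p$. This contradicts \eqref{eq:PhiA}.

Hence $\Phi_1(g)\neq0$ for some $\ell$-new eigenform $g$. It is also new at each $q\mid N_A$, because $A[p]$ is ramified there.
\end{proof}

\section{On the conjecture of Mazur--Tate--Teitelbaum}

\subsection{Multiplicities of algebraic representations}
Let $G=\mathrm{PGL}_2(\QQ_p)$ and $K=\mathrm{PGL}_2(\ZZ_p)$, with the Haar measure for which $\vol K=1$. Let $J$ be the normaliser of the standard Iwahori subgroup. It contains that subgroup with index two, so $\vol J=2/(p+1)$. Let $\mathrm{sgn}$ be the corresponding quadratic character of $J$.

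The first congruence subgroup $G_1$ of $\mathrm{SL}_2(\ZZ_p)$ embeds as a torsion-free open subgroup of $K\cap J$. For a compact open subgroup $U\subset G$ put $\Lambda(U)=\ZZ_p[[U]][1/p]$. The ring $\Lambda(G_1)$ is a Noetherian domain. For a finitely generated module $Y$ over it, put
\[
\rk Y=\vol(G_1)\cdot\mathrm{rank}_{\Lambda(G_1)}Y .
\]
Let $\mathcal V_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$, an algebraic representation of $G$. We use the following case of \cite[Theorem 1.4]{Fu}: if $\rk Y=0$, then the dimension of the coinvariants $(Y\otimes\mathcal V_k)_{G_1}$ is bounded independently of $k$.

\begin{lemma}\label{lem:mult}
Let $U$ be $K$ or $J$, and let $Y$ be a finitely generated $\Lambda(U)$-module. Then, as the even integer $k$ varies,
\[
\dim(Y\otimes\mathcal V_k)_U=\frac{\rk Y}{\vol U}\,(k-1)+O(1).
\]
\end{lemma}

\begin{proof}
A finite normal subgroup of $U$ centralises an open subgroup of $G$, so it is trivial. Hence $\mathbb F_p[[U]]$ is a prime ring \cite[Theorem A]{AB}. The ring $\ZZ_p[[U]]$ is $p$-torsion-free and $p$-adically separated, so it is prime too. By Goldie's theorem, the classical quotient ring $\mathcal Q$ of $\Lambda(U)$ is simple Artinian. Thus $\mathcal Q\otimes Y^a\cong\mathcal Q^b$ for some $a\geq1$ and $b\geq0$, and comparing ranks gives $b/a=\rk Y/\vol U$.

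Clearing denominators, we get maps $\Lambda(U)^b\to Y^a$ and $Y^a\to\Lambda(U)^b$ whose cokernels have rank zero. The functor $(-\otimes\mathcal V_k)_U$ is right exact. It has dimension $k-1$ on $\Lambda(U)$, and bounded dimension on the two cokernels by Fu's theorem. The first map gives the upper bound and the second gives the lower bound.
\end{proof}

\subsection{Counting exceptional forms}
We keep the choices of \S\ref{ss:choices}. Let $\mathcal F_k$ be the set of newforms $g$ of weight $k$ and trivial character whose level is $N_A\ell$ times a power of $p$, and for which $V_g$ reduces to $A[p]$.

\begin{prop}\label{prop:count}
There is $\delta_0>0$ such that the number of exceptional $g\in\mathcal F_k$ with $\Phi_1(g)\neq0$ is $\delta_0k+O(1)$.
\end{prop}

\begin{proof}
Let $Q$ be the quaternion algebra over $\QQ$ ramified at $\ell$ and $\infty$. Let $U^p$ be the group of units away from $p$ of the completion of an Eichler order of level $N_A$. The group $G$ acts on the compact space
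\[
\mathcal X=Q^\times\backslash(Q\otimes\mathbb A_{\rm f})^\times/\mathbb A_{\rm f}^\times U^p .
\]
The subgroup $G_1$ has finitely many orbits. They are free, since the stabilisers are finite and $G_1$ is torsion-free.

Let $\mathcal S$ be the $\mathfrak m$-part of the module of continuous functions $\mathcal X\to\ZZ_p$. It is a direct summand. The Galois representation over its completed Hecke algebra gives an action of $\mathscr R$ on $\mathcal S$ commuting with $G$. The dual $\mathcal M=\Hom(\mathcal S,\ZZ_p)[1/p]$ is a direct summand of a finite free $\Lambda(G_1)$-module.

Let $(U,\theta)$ be $(K,1)$ or $(J,\mathrm{sgn})$, and put
\[
S_k(U,\theta)=\Hom_U\big(\mathcal V_k\otimes\theta,\mathcal S[1/p]\big).
\]
This is the dual of $(\mathcal M\otimes\theta\otimes\mathcal V_k)_U$, and it is a space of classical forms of weight $k$ on $Q^\times$. Every form occurring in it is new at $N_A$, since $A[p]$ is ramified at each prime dividing $N_A$. So the Jacquet--Langlands correspondence gives
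\begin{equation}\label{eq:JL}
S_k(U,\theta)\otimes\overline\QQ_p=\bigoplus_{g\in\mathcal F_k}\Hom_U(\theta,\pi_{g,p}),
\end{equation}
where $\pi_{g,p}$ is the local component of $g$ at $p$. The element $\Phi_1$ acts on the summand of $g$ by $\Phi_1(g)$.

By Proposition~\ref{prop:one}, $\Phi_1$ acts non-trivially on $S_2(K,1)$, and hence on $\mathcal M$. As $\mathcal M$ is torsion-free over $\Lambda(G_1)$, the number
\[
\mu=\rk(\Phi_1\mathcal M)=\rk\mathcal M-\rk(\mathcal M/\Phi_1\mathcal M)
\]
is positive. Apply Lemma~\ref{lem:mult} to $\mathcal M\otimes\theta$ and to $(\mathcal M/\Phi_1\mathcal M)\otimes\theta$. It shows that the rank of the operator $\Phi_1$ on $S_k(U,\theta)$ is $\mu(k-1)/\vol U+O(1)$.

In \eqref{eq:JL}, an unramified $\pi_{g,p}$ contributes one dimension for $(K,1)$ and one for $(J,\mathrm{sgn})$. The Steinberg representation, which corresponds to exceptional $g$, contributes one dimension for $(J,\mathrm{sgn})$ and none for $(K,1)$. No other representation contributes. Subtracting the two ranks, we find that the required number is
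\[
\mu\Big(\frac{p+1}{2}-1\Big)(k-1)+O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem D}
Suppose that $(-1)^{k/2}=\epsilon$, and let $g\in\mathcal F_k$ be exceptional with $\Phi_1(g)\neq0$. Put $f_i=g\otimes\eta_i$. Since $\eta_i(p)=1$, both $f_i$ are exceptional, and they have the same Galois representation at $p$.

We first compute their root numbers. At a prime $q\mid N_A\ell$, the representation $V_g$ is an extension of $\mu_q$ by $\mu_q(1)$, where $\mu_q$ is unramified with $\mu_q(\mathrm{Fr}_q)=\pm1$. The local root number is $-\mu_q(\mathrm{Fr}_q)$.
\begin{itemize}
\item For $q\mid N_A$, the reduction of $\mu_q$ is the character on the inertia coinvariants of $A[p]$. So $g$ and $A$ have the same local root number.
\item For $q=\ell$, comparing traces modulo $p$ gives $\mu_\ell(\mathrm{Fr}_\ell)(\ell+1)\equiv\ell+1\not\equiv0$. So the local root number is $-1$.
\end{itemize}
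The local root number at $p$ is also $-1$. Hence $\varepsilon(g)=(-1)^{k/2-1}\varepsilon(A)$. Using $\varepsilon(A^{\eta_i})=(-1)^i$ and \eqref{eq:ell}, we get
\[
\varepsilon(f_i)=\varepsilon(g)\,\eta_i(-N_A\ell p)=(-1)^{k/2-1}\,\varepsilon(A^{\eta_i})\,\eta_i(\ell)=-1\qquad(i=0,1).
\]
In particular $L(f_i,k/2)=0$.

By Proposition~\ref{prop:univ}, the specialisation of $Z_0\wedge Z_1$ at $g$ is a multiple of $\res_pz_{f_0}\wedge\res_pz_{f_1}$. Since $\Phi_1(g)\neq0$, the latter is not divisible by $\sigma^2$. By Proposition~\ref{prop:pair}, some $f\in\{f_0,f_1\}$ satisfies $\ord_{s=k/2}L_p(f,s)=2$.

For this $f$, Theorem A gives $r\leq1$. By Nekov\'a\v r's parity theorem \cite[Theorem B]{Ne13}, we have $(-1)^r=\varepsilon(f)$ for every newform of even weight and trivial character whose residual representation at the odd prime $p$ is irreducible. So $r=1$. The left side of the formula in Theorem A is then non-zero. Hence $c_f\neq0$ and $\hp$ is non-degenerate.

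Each $f$ arises from at most two forms $g$. By Proposition~\ref{prop:count}, we have produced at least $\delta_0k/2-O(1)$ forms $f$. Their levels divide $N_A\ell D_0^2D_1^2p$, where $D_i$ is the conductor of $\eta_i$. Carry out the construction for both signs $\epsilon$, and let $N$ be the least common multiple of the two integers $N_A\ell D_0^2D_1^2$. This proves Theorem D.\qed

\end{document}
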